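# Small faces and simplex quotients of high-dimensional polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex polytope of dimension at least $k(k+1)/2$ has a $k$-face from a finite list depending only on $k$. We deduce Perles' conjecture that every polytope of sufficiently high dimension has a $k$-simplex as a quotient. Both results rest on a new inequality between consecutive face numbers of arbitrary polytopes. This inequality also proves Björner's conjecture that $f$-vectors increase on their first quarter and decrease on their last quarter.

## 1. Introduction

All polytopes are convex, and none is assumed rational. The *rank* of a polytope is its dimension plus one. Every interval $[F,G]$ in the face lattice of $P$ is the face lattice of a polytope $G/F$, called a *quotient* of $P$. A *flag* is a maximal chain of faces, and $\varphi(P)$ denotes the number of flags.

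### The problems and what was known

Every 3-polytope has a 2-face with at most five vertices, and it has a triangle as a face or as a vertex figure. Two conjectures extend these facts; see [K90, MKK].

* **Bounded face conjecture (Kalai).** For every $k$ there is a finite list of combinatorial types such that every polytope of sufficiently high dimension has a $k$-face in the list.
* **Simplex quotient conjecture (Perles).** For every $k$, every polytope of sufficiently high dimension has a $k$-simplex as a quotient.

Kalai [K90] proved that every 5-polytope has a triangular or quadrilateral 2-face. Meisinger, Kleinschmidt and Kalai [MKK] gave computer-aided proofs of both conjectures for $k=3$, in dimension at least 9. Their theorem on faces assumed rationality, which Karu's theorem [Ka] makes unnecessary. Recently De Loera, Fang, Guo, Lu and Zheng [DFGLZ] showed that every polytope of dimension at least 15 has a 3-face with at most 13 facets.

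For simple polytopes, the bounded face conjecture follows from Nikulin's inequalities (see [K90, DFGLZ]). For this class, [DFGLZ] also proves Kalai's stronger conjecture that a simplex or cube face must occur. For arbitrary polytopes, to my knowledge, both conjectures above were open for every $k\ge4$.

A third conjecture, due to Björner [Z, Conjecture 2.2], says that for $d\geq 3$ every $d$-polytope satisfies
$$f_0<f_1<\dots<f_{\lceil (d-1)/4\rceil},\qquad f_{\lfloor 3(d-1)/4\rfloor}>\dots>f_{d-1}.\tag{1}$$
It was known for $d\le5$, and for simple and simplicial polytopes [Bj]. For arbitrary polytopes, Hinman [H1] proved
$$f_k\ge\tfrac12\left[\tbinom{\lceil d/2\rceil}{k}+\tbinom{\lfloor d/2\rfloor}{k}\right]f_0.\tag{2}$$
He extended the dual form of (2) to shellable CW spheres in [H3]. These bounds compare $f_k$ only with the ends of the $f$-vector.

### New results

**Theorem 1.** For $k\ge1$, every polytope of dimension at least $k(k+1)/2$ has a $k$-face with at most $(2^k k!)^{k(k+1)/2}$ flags.

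**Theorem 2.** For $k\ge2$, every polytope of dimension at least $500(k+1)^4\log^2(k+1)$ has a $k$-simplex as a quotient.

Logarithms are natural. A polytope has at least as many flags as vertices, so these theorems prove the first two conjectures for all $k$. For $k=3$, Theorem 1 lowers the required dimension from 9 to 6, with a larger list. The cube–simplex conjecture itself is not proved here.

**Theorem 3.** For every $d$-polytope and $0\le k<d/2$,
$$(k+1)f_{k+1}\ \ge\ \left(\tfrac d2-k\right)f_k,$$
and the inequality is strict if $k\ge1$.

For simple polytopes, the non-strict inequality follows from Nikulin's. For even $d$, multiplying these inequalities gives (2). The constants are then optimal, because duals of cyclic polytopes satisfy $f_k/f_0\to\binom{d/2}{k}$ [H2].

**Corollary 4.** Björner's conjecture (1) holds. In particular, the $f$-vector of every 6-polytope is unimodal.

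*Proof.* If $k+1\le\lceil(d-1)/4\rceil$, then $d/2-k\ge k+1$. Theorem 3 gives $f_{k+1}>f_k$, using $d\ge3$ when $k=0$. The other half of (1) follows by duality. For $d=6$ we obtain $f_0<f_1<f_2$ and $f_3>f_4>f_5$. ∎

Unimodality in dimension 6 was left open in [W].

### Method

Two of our steps resemble an argument of [H3]. There, the boundary of each cell in a shelling is split into a beginning part and an ending part. This splitting has two properties.

1. The two parts have interior faces of at most complementary dimensions. Contributions can therefore be paired so that their average is at most the middle dimension.
2. A face interior to a beginning part determines its cell and is interior to the whole complex.

Section 2 contains an algebraic analogue of the first property, in which the hard Lefschetz theorem supplies the pairing. Section 3 applies the resulting inequality to intervals of the face lattice and proves Theorem 1. Section 4 uses an analogue of the second property to show that, without simplex quotients, vertex numbers grow doubly exponentially. This contradicts Theorem 1.

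## 2. Proof of Theorem 3

Let $\Sigma$ be the normal fan of the polytope in the Euclidean space $V=\mathbb R^d$. Let $\ell$ be the support function, which is conewise linear and strictly convex. Put $i=d-k$. Then $\Sigma$ has $f_k$ cones of dimension $i$ and $f_{k+1}$ cones of dimension $i-1$. Write $V_\sigma$ for the span of a cone $\sigma$.

We will construct a nonsingular $f_k\times f_k$ matrix of rational functions. We then compare the degree of its determinant with its poles.

### 2.1. Results quoted

Let $A$ be the ring of polynomials on $V$, with linear forms in degree 1. Let $\mathfrak m$ be the ideal generated by the linear forms, and write $\overline N=N/\mathfrak mN$ for a graded $A$-module $N$.

Fix a simplicial subdivision $\Delta$ of $\Sigma$. For a subfan $\Theta\subseteq\Sigma$, let $\mathcal A(\Theta)$ consist of the continuous functions on its support that are polynomial on each cone of $\Delta$. Let $\mathcal L$ be the combinatorial intersection cohomology sheaf of $\Sigma$. We use the following results of [BBFK, BL, Ka]; see the introduction and Section 1 of [Ka].

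**(I) Decomposition and flabbiness.** As a sheaf of graded modules over the $\Sigma$-conewise polynomial functions, $\mathcal L$ is a direct summand of $\mathcal A$. Its stalk at the zero cone is $\mathbb R$. Every section of $\mathcal L$ on a subfan extends to $\Sigma$.

**(II) Poincaré duality.** For $\sigma\in\Sigma$, let $\mathcal A(\sigma,\partial\sigma)$ and $\mathcal L(\sigma,\partial\sigma)$ be the modules of sections on $\sigma$ that vanish on its boundary. Both $\overline{\mathcal A(\sigma,\partial\sigma)}$ and $\overline{\mathcal L(\sigma,\partial\sigma)}$ are one-dimensional in degree $\dim\sigma$. This is duality with degree zero for two quasi-convex fans in $V_\sigma$: the subdivision $\Delta|_\sigma$, and the fan of faces of $\sigma$.

**(III) Hard Lefschetz.** The $A$-module $M=\mathcal L(\Sigma)$ is finitely generated, and $\overline M$ lies in degrees $0,\dots,d$. The map $\ell^{d-2j}:\overline M_j\to\overline M_{d-j}$ is an isomorphism for $j\le d/2$.

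By (I), we regard elements of $M$ as functions, and $M_0$ consists of the constants. By the Lefschetz decomposition, there are homogeneous elements $e_1=1,e_2,\dots$ of $M$, of degrees $a_t\le d/2$, such that the elements $\ell^be_t$ generate $M$ over $A$ and
$$\ell^{d-2a_t+1}e_t\in\mathfrak mM.\tag{3}$$

### 2.2. Residues

Let $\tau$ be a simplicial cone with generators $v_1,\dots,v_r$ and dual coordinates $x_1,\dots,x_r$ on $V_\tau$. Put
$$\Phi_\tau=\|v_1\wedge\dots\wedge v_r\|\,x_1\cdots x_r.$$
This does not depend on the lengths of the generators. For the zero cone put $\Phi=1$.

Following Brion [Br], for $\sigma\in\Sigma$ and a section $f$ of $\mathcal A$ on $\sigma$, define
$$I_\sigma f=\sum_\tau \frac{f|_\tau}{\Phi_\tau}.$$
The sum runs over the maximal cones of $\Delta|_\sigma$, and each term is viewed as a rational function on $V_\sigma$. The map $I_\sigma$ is $A$-linear and lowers degrees by $\dim\sigma$.

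For a facet $\eta$ of $\sigma$, let $x_{\sigma\eta}$ be the unit linear form on $V_\sigma$ that vanishes on $\eta$ and is nonnegative on $\sigma$.

**Lemma 5.** The function $\big(\prod_\eta x_{\sigma\eta}\big)I_\sigma f$ is a polynomial, and
$$(x_{\sigma\eta}I_\sigma f)|_{V_\eta}=I_\eta f.$$
In particular, $I_\sigma1\ne0$.

*Proof.* Each summand has at most simple poles, along hyperplanes. Fix a hyperplane $H=\{x=0\}$ of $V_\sigma$, with $x$ a unit form.

If $\tau$ has a facet $\tau'$ spanning $H$, then $(\Phi_\tau/x)|_H=\pm\Phi_{\tau'}$, with the sign of $x$ on $\tau$. Thus $(xI_\sigma f)|_H$ is the sum of the corresponding terms $\pm f|_{\tau'}/\Phi_{\tau'}$. An interior cone $\tau'$ occurs twice, with opposite signs. What remains is $I_\eta f$ if $x=x_{\sigma\eta}$, and zero if no facet of $\sigma$ spans $H$. In the latter case there is no pole along $H$.

The last assertion follows by induction on $\dim\sigma$. ∎

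**Lemma 6.** For every $i$-cone $\sigma$ there is $f\in M_i$ with $I_\sigma f=1$ and $I_{\sigma'}f=0$ for all other $i$-cones $\sigma'$.

*Proof.* By Lemma 5, $I_\sigma$ takes polynomial values on $\mathcal A(\sigma,\partial\sigma)$. It therefore vanishes there in degrees below $i$, and it induces a functional on $\overline{\mathcal A(\sigma,\partial\sigma)}_i$. This functional is nonzero: for a maximal cone $\tau$ of $\Delta|_\sigma$, it takes the value 1 on $\Phi_\tau$ extended by zero.

By (I), $\overline{\mathcal L(\sigma,\partial\sigma)}_i$ injects into this space. By (II), the injection is an isomorphism. Hence some $f\in\mathcal L(\sigma,\partial\sigma)_i$ has $I_\sigma f=1$. Extend $f$ by zero to all other cones of dimension at most $i$, and then to $\Sigma$ by (I). ∎

### 2.3. A determinant bound

Let $\xi:\mathbb R^{k+1}\to V$ be a linear map with indeterminate entries. For an $i$-cone $\sigma$, choose linear forms $z_1,\dots,z_k$ defining $V_\sigma$. Let $u_\sigma$ be the vector of signed maximal minors of the $k\times(k+1)$ matrix with rows $z_s\circ\xi$. For $k=0$, take $u_\sigma=1$.

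The entries of $u_\sigma$ are nonzero polynomials of degree $k$ in $\xi$. The point $p_\sigma=\xi u_\sigma$ lies in $V_\sigma$.

For a subspace $W$ of dimension $i-1$, let $D_W$ be the determinant of
$$\mathbb R^{k+1}\xrightarrow{\ \xi\ }V\longrightarrow V/W,\tag{4}$$
in a fixed basis of $V/W$. As a generic determinant, $D_W$ is irreducible of degree $k+1$. It is nonzero exactly when the image of $\xi$ is a complement of $W$. Hence different subspaces give nonproportional polynomials. Laplace expansion gives
$$x_{\sigma\eta}(p_\sigma)=c_{\sigma\eta}D_{V_\eta},\qquad c_{\sigma\eta}\in\mathbb R\setminus\{0\}.\tag{5}$$

A *test* is a pair $(\alpha,f)$, where $\alpha\in\mathbb N^{k+1}$ and $f\in M_{i-|\alpha|}$. Its column, indexed by the $i$-cones, has entries
$$E_\sigma(\alpha,f)=u_\sigma^\alpha\,(I_\sigma f)(\xi u_\sigma).$$
These entries are unchanged by rescaling $u_\sigma$. They are homogeneous rational functions of $\xi$ of degree $-|\alpha|$.

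**Lemma 7.** If the columns of $f_k$ tests $(\alpha,f)$ form a nonsingular matrix $E$, then
$$\sum|\alpha|\le(k+1)f_{k+1}.$$

*Proof.* By Lemma 5 and (5), the entries have at most simple poles, and only along the hypersurfaces $D_{V_\eta}=0$. Fix a subspace $W$ spanned by exactly $r\geq1$ of the $(i-1)$-cones, and put $D=D_W$. We claim that $\det E$ has a pole of order at most $r$ along $D=0$.

The matrix $DE$ has entries in the discrete valuation ring $\mathbb R[\xi]_{(D)}$. Reduce it to the residue field $K$. Row $\sigma$ becomes zero unless $\sigma$ has a facet $\eta$ spanning $W$. In that case, by Lemma 5 and (5), its entries become
$$c_{\sigma\eta}^{-1}\,u_\sigma^\alpha\,(I_\eta f)(\xi u_\sigma).\tag{6}$$
The evaluation is defined because the forms of the other facets of $\sigma$ are nonzero at $p_\sigma$ over $K$, again by (5).

A nonzero polynomial of degree $k$ is not divisible by $D$. Hence, over $K$, the map (4) has rank $k$ and $u_\sigma\neq0$. By (5), $u_\sigma$ lies in the kernel of (4). So the vectors $u_\sigma$ for the cones $\sigma\supset\eta$ are proportional.

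In every column, (6) is homogeneous in $u_\sigma$ of degree
$$|\alpha|+\deg f-(i-1)=1.$$
Therefore the rows belonging to one $\eta$ are proportional, and $DE$ has rank at most $r$ over $K$. It follows that $\det(DE)$ vanishes to order at least $f_k-r$. This proves the claim.

Consequently $\det E\cdot\prod_\eta D_{V_\eta}$, with the product over all $(i-1)$-cones, is a nonzero polynomial. Its degree is $(k+1)f_{k+1}-\sum|\alpha|$, which must be nonnegative. ∎

### 2.4. Pairing the columns

We choose the tests greedily, as in algebraic shifting (compare [K91]).

Fix a generic real $\xi$. Then all $D_{V_\eta}$, all first coordinates of the $u_\sigma$, and all values $(I_\sigma1)(p_\sigma)$ are nonzero. Rescale so that $u_\sigma=(1,y_\sigma)$ with $y_\sigma\in\mathbb R^k$, and $p_\sigma=\xi(1,y_\sigma)$. We will use the following observation twice.

$(*)$ For $q\in A$, the value $q(p_\sigma)$ is a polynomial in $y_\sigma$ of degree at most $\deg q$, with coefficients independent of $\sigma$.

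A *symbol* is a triple $(t,b,\beta)$, where $t$ indexes a generator $e_t$, $b\in\mathbb N$ and $\beta\in\mathbb N^k$. Its *level* is $a_t+b$, and its *weight* is $a_t+b+|\beta|$. Its vector in $\mathbb R^{f_k}$ has coordinates
$$y_\sigma^\beta\,\big(I_\sigma(\ell^be_t)\big)(p_\sigma)=y_\sigma^\beta\,\ell_\sigma(p_\sigma)^b\,(I_\sigma e_t)(p_\sigma),$$
where $\ell_\sigma$ is the linear form on $V_\sigma$ that agrees with $\ell$ on $\sigma$.

Order the symbols lexicographically by $(\text{weight},\text{level},t,\beta)$. Call a symbol *selected* if its vector is not in the span of the vectors of earlier symbols.

**(a) Exactly $f_k$ symbols are selected, and all have weight at most $i$.** By Lemma 6, the vectors $((I_\sigma f)(p_\sigma))_\sigma$ with $f\in M_i$ span $\mathbb R^{f_k}$. Express $f$ in the generators $\ell^be_t$ and apply $(*)$. This shows that the vectors of symbols of weight at most $i$ already span.

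**(b) If $(t,b+1,\beta)$ is selected, so is $(t,b,\beta)$.** Raising $b$ by one preserves the order of symbols and multiplies their vectors by a fixed diagonal matrix. It therefore takes unselected symbols to unselected symbols. The same holds for raising a coordinate of $\beta$.

**(c) Every selected symbol has $b\le d-2a_t$.** By (3) and $(*)$, the vector of $(t,d-2a_t+1,0)$ is a combination of vectors of symbols with no larger weight and strictly smaller level. So this symbol is unselected. By the argument for (b), so is every symbol obtained from it by raising $b$ or $\beta$.

To a selected symbol attach the test
$$\alpha=(i-\text{weight},\,\beta),\qquad f=\ell^be_t.$$
Then $|\alpha|=i-\text{level}$. At our chosen $\xi$, the column of this test is the vector of the symbol. Thus the matrix of these tests is nonsingular, and Lemma 7 gives
$$(k+1)f_{k+1}\ \ge\sum_{\text{selected}}(i-\text{level}).\tag{7}$$

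Group the selected symbols by $(t,\beta)$. By (b) and (c), the levels in a group are $a_t,a_t+1,\dots,a_t+B$ for some $B\le d-2a_t$. Pair the beginning of this list with its end. Paired levels sum to $2a_t+B\le d$, so the mean level is at most $d/2$. The right side of (7) is therefore at least
$$(i-d/2)f_k=(d/2-k)f_k.$$

Finally, suppose $k\ge1$. The first symbol $(1,0,0)$ has a nonzero vector, so it is selected. Its group has $a_1=0$ and, by (a), $B\le i<d$. This group has mean level strictly below $d/2$, so the inequality is strict. ∎

## 3. Proof of Theorem 1

Let $P$ have rank $n$. For positive integers $x_1,\dots,x_s$ with sum $n$, let $[x_1,\dots,x_s]$ be the number of chains
$$\varnothing=F_0<F_1<\dots<F_s=P$$
whose successive rank differences are $x_1,\dots,x_s$. Thus $\varphi(P)=[1,\dots,1]$.

**Lemma 8.** For two adjacent equal entries,
$$[\dots,x,x,\dots]\le 2x\,[\dots,x+1,x-1,\dots],$$
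where an entry $0$ is deleted.

*Proof.* Fix all faces of the chain except the one between these two entries. Its neighbours bound a quotient $Q$ of dimension $2x-1$. The numbers of ways to complete the two types of chain are $f_{x-1}(Q)$ and $f_x(Q)$. Theorem 3 gives $f_{x-1}(Q)\le2x\,f_x(Q)$. For $x=1$, this just says that a segment has two vertices. ∎

Passing to a face, assume that $\dim P=k(k+1)/2$, so that $n=k(k+1)/2+1$. We transform the list $(1,\dots,1)$ by the moves of Lemma 8, absorbing its entries from left to right.

The processed prefix will always be the list $r,r-1,\dots,1$ with one entry $j$ omitted, where $1\le j\le r$. Call this *state* $(r,j)$. The initial prefix $(1)$ is state $(2,2)$. We absorb the next $1$ as follows.

* If $j=1$, no move is needed. The new state is $(r+1,r+1)$.
* If $j\ge2$, the extended prefix ends in $j-1,\dots,2,1,1$. Apply the move with $x=1,2,\dots,j-1$ in turn. This ending becomes $j,j-2,\dots,1$, so the new state is $(r,j-1)$. The product of the factors $2x$ is $2^{j-1}(j-1)!$.

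For example, the first prefixes are
$$(1),\ (2),\ (2,1),\ (3,1),\ (3,2),\ (3,2,1),\ (4,2,1).$$

The entries in state $(r,j)$ sum to $r(r+1)/2-j$. After $n-1$ absorptions we therefore reach state $(k+1,k)$. Throughout the process $j\le k+1$, so
$$\varphi(P)\le(2^kk!)^{k(k+1)/2}\,[k+1,k-1,\dots,1].$$

In each chain counted on the right, $F_1$ is a $k$-face. The chain extends to at least $\varphi(F_1)$ flags of $P$, and different chains extend to different flags. Hence
$$\varphi(P)\ge[k+1,k-1,\dots,1]\cdot\min_{\dim F=k}\varphi(F).$$
Comparing the two inequalities proves the theorem. ∎

## 4. Proof of Theorem 2

A set of vertices *generates* a polytope $X$ if it lies in no proper face of $X$. A simplex is generated only by its whole vertex set. The next lemma shows that every other polytope has many generating sets smaller than its rank.

Its proof resembles the beginning/ending splitting of [H3], applied to the simplices of a triangulation. We define the splitting by visibility from a point, as in half-open decompositions [KV].

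**Lemma 9.** A polytope $X$ of rank $m$ that is not a simplex has at least $\varphi(X)/(2\,m!)$ generating sets of size at most $m-1$.

*Proof.* Triangulate $X$ without new vertices. Let $t\ge2$ be the number of maximal simplices.

We first show that $\varphi(X)\le m!\,t$. Given a flag $F_1<\dots<F_m$, indexed by rank, choose successively simplices $\tau_1\subset\dots\subset\tau_m$ of the triangulation with $\tau_s$ full-dimensional in $F_s$. This gives a maximal simplex with an ordering of its vertices. These data determine the flag, since $F_s=X\cap\operatorname{aff}\tau_s$.

Now choose a generic interior point $q$ of $X$. For a maximal simplex $\tau$, let $S(\tau)$ be the set of its vertices at which the barycentric coordinate of $q$ is positive. The beginning part of $\partial\tau$ consists of the facets visible from $q$, and these are exactly the facets containing $S(\tau)$. The set $S(\tau)$ is nonempty. It has at most $m-1$ elements unless $\tau$ is the one simplex containing $q$.

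Let $z$ be the barycentre of $S(\tau)$. For small $\varepsilon>0$, the point $z+\varepsilon(z-q)$ has all its barycentric coordinates in $\tau$ positive, so it is interior to $\tau$. Thus $S(\tau)$ determines $\tau$. Moreover, $z$ lies between this point and $q$, so $z$ is interior to $X$. Thus $S(\tau)$ generates $X$.

We obtain $t-1\ge t/2\ge\varphi(X)/(2\,m!)$ distinct generating sets of size at most $m-1$. ∎

Put $m=k+1\ge3$, and suppose that $P$ has no simplex quotient of rank $m$. For $1\le r\le\operatorname{rank}P$, let $v_r$ be the least number of vertices of a rank-$r$ quotient of $P$. Clearly $v_r\ge r$. Also $v_r\ge v_{r-1}$, because a facet of a quotient is a quotient.

**Lemma 10.** For $2m\le r\le\operatorname{rank}P$,
$$v_{r-m}^{\,m}\le2m^2\,v_r^{\,m-1}.$$

*Proof.* Let $Y$ be a rank-$r$ quotient with $v_r$ vertices. We count the chains $F_1<\dots<F_m$ of faces of $Y$ with $\operatorname{rank}F_s=s$.

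Given $F_s$, the choices of $F_{s+1}$ are the vertices of $Y/F_s$, a quotient of $P$ of rank $r-s$. So the number of chains is at least
$$v_rv_{r-1}\cdots v_{r-m+1}\ge v_{r-m}^{\,m}.$$

The same number equals $\sum_X\varphi(X)$, where $X$ runs over the rank-$m$ faces of $Y$. None of these faces is a simplex, and each set of vertices of $Y$ generates only one face. By Lemma 9 and $v_r\ge2m$,
$$\sum_X\varphi(X)\le2\,m!\sum_{s=1}^{m-1}\binom{v_r}{s}\le2\,m!\,(m-1)\frac{v_r^{\,m-1}}{(m-1)!}\le2m^2v_r^{\,m-1}.\qquad\blacksquare$$

Set $w_r=\log\big(v_r/(2m^2)\big)$. Lemma 10 says that
$$w_r\ge\frac m{m-1}\,w_{r-m}.$$
Define
$$s=\lceil24\,m\log m\rceil,\qquad N=6m^2+sm.$$
Since $m\ge3$, we have $N\le31m^2\log m\le m^6$.

Suppose that $\dim P\ge500\,m^4\log^2m$. Then $\dim P\ge N(N-1)/2$, so in particular $v_N$ is defined. Since $w_{6m^2}\ge\log3>1$, iterating the recurrence gives
$$\log v_N\ge w_N\ge\Big(\frac m{m-1}\Big)^s\ge e^{s/m}\ge m^{24}\ge N^4.$$

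On the other hand, Theorem 1 gives a face $F$ of rank $N$ with
$$\log v_N\le\log\varphi(F)\le\frac{N(N-1)}2\log\!\big(2^{N-1}(N-1)!\big)\le\frac{N^3}2\log(2N)<N^4.$$
This contradiction proves Theorem 2. ∎

## References

[BBFK] G. Barthel, J.-P. Brasselet, K.-H. Fieseler, L. Kaup, *Combinatorial intersection cohomology for fans*, Tohoku Math. J. 54 (2002), 1–41.

[Bj] A. Björner, *Partial unimodality for f-vectors of simplicial polytopes and spheres*, in Jerusalem Combinatorics '93, Amer. Math. Soc., 1994, 45–54.

[BL] P. Bressler, V. Lunts, *Intersection cohomology on nonrational polytopes*, Compositio Math. 135 (2003), 245–278.

[Br] M. Brion, *The structure of the polytope algebra*, Tohoku Math. J. 49 (1997), 1–32.

[DFGLZ] J. A. De Loera, E. X. Fang, S. Guo, J. Lu, H. Zheng, *On unavoidable faces of high-dimensional polytopes*, arXiv:2609.00397.

[H1] J. Hinman, *A positive answer to Bárány's question on face numbers of polytopes*, arXiv:2204.02568.

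[H2] J. Hinman, *Lower bounds on face numbers of polytopes with m facets*, arXiv:2401.15361.

[H3] J. Hinman, *Face numbers of shellable CW balls and spheres*, arXiv:2409.08427.

[K90] G. Kalai, *On low-dimensional faces that high-dimensional polytopes must have*, Combinatorica 10 (1990), 271–280.

[K91] G. Kalai, *The diameter of graphs of convex polytopes and f-vector theory*, in Applied Geometry and Discrete Mathematics, Amer. Math. Soc., 1991, 387–411.

[Ka] K. Karu, *Hard Lefschetz theorem for nonrational polytopes*, Invent. Math. 157 (2004), 419–447.

[KV] M. Köppe, S. Verdoolaege, *Computing parametric rational generating functions with a primal Barvinok algorithm*, Electron. J. Combin. 15 (2008), R16.

[MKK] G. Meisinger, P. Kleinschmidt, G. Kalai, *Three theorems, with computer-aided proofs, on three-dimensional faces and quotients of polytopes*, Discrete Comput. Geom. 24 (2000), 413–420.

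[W] A. Werner, *Unimodality and convexity of f-vectors of polytopes*, arXiv:math/0512131.

[Z] G. M. Ziegler, *Convex polytopes: extremal constructions and f-vector shapes*, arXiv:math/0411400.
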